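\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref,enumerate}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\val}{val}
\newcommand{\cs}{\mathrm{C}^*}
\newcommand{\js}{\mathcal{Z}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\two}{\mathrm{II}_1}
\newcommand{\op}{\mathrm{op}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The Weyl problem for normal operators is undecidable}
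\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no algorithm approximates the norm distance between the unitary orbits of two normal elements of the hyperfinite $\two$ factor $\R$ from their spectral measures, and that the corresponding problem for matrices is NP-hard. The distance also depends on the ambient factor: as a metric on measures, it determines a McDuff factor up to taking opposites and mutual embedding into ultrapowers. For normal elements with convex spectra in a simple, separable, unital, nuclear, $\js$-stable tracial $\cs$-algebra, we compute the distance exactly in terms of the metric of $\R$, with no assumption on real rank or on the trace simplex. The problem is therefore also undecidable in the CAR and Jiang--Su algebras.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the \emph{Weyl problem}, which asks for a computation of
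\[
d_A(x,y)=\inf_{u\in\mathcal{U}(A)}\|uxu^*-y\|
\]
from the spectral data of normal elements $x,y$ of a unital operator algebra $A$. For self-adjoint \cite{Weyl} and unitary \cite{BD} matrices, the answer is the optimal matching distance between eigenvalues, that is, the Wasserstein distance $W_\infty$ between spectral measures. For normal matrices, $W_\infty$ is correct up to a universal constant \cite{BDM}, but Holbrook \cite{Holbrook} showed that equality can fail. The estimate up to a constant persists in factors \cite{Davidson,HN}; see also \cite[\S7]{Sherman}.

The $\cs$-algebraic problem is studied in \cite{HL,JST,JSV,J1,J2}. There one finds upper bounds by $W_\infty$, equality for special classes of elements, and exact formulas for two modified distances. In \cite{JSV,J1} the distance is tested on all $1$-Lipschitz functions of the operators, and in \cite{J2} it is measured in the $2$-norm. These results, like those for self-adjoint elements, suggest that the original distance should be given by some corrected transport formula, valid in all finite factors and all sufficiently regular $\cs$-algebras.

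We prove that there is no such formula. First, the distance cannot be computed. For a $\two$ factor $M$ and compactly supported probability measures $\mu,\nu$ on $\cc$, put
\begin{equation}\label{eqn:WM}
W_M(\mu,\nu)=\inf\{\|x-y\| \mid x,y\in M\text{ normal},\ \mu_x=\mu,\ \mu_y=\nu\},
\end{equation}
where $\mu_x$ is the spectral measure of $x$ under the trace. Then $d_M(x,y)=W_M(\mu_x,\mu_y)$. Throughout, $X\subseteq\cc$ is the closed unit square and $\mathcal{M}_f(X)$ is the set of faithful probability measures on it. A \emph{step measure} is one with a strictly positive rational density that is constant on the cells of a uniform square grid in $X$. To \emph{approximate} a quantity is to compute it to within any rational tolerance supplied with the input.

\begin{thm}\label{thm1}
Let $a,b$ range over pairs of diagonal matrices in $M_n(\qq[i])$, $n\in\nn$.
\begin{enumerate}[(i)]
\item No algorithm approximates $d_{M_n(\R)}(a,b)$, and no algorithm approximates $\inf_l d_{M_{nl}}(a\otimes1_l,b\otimes1_l)$.
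\item No algorithm approximates $W_\R$ on pairs of step measures.
\item It is NP-hard to compute $d_{M_n}(a,b)$ to within an error that is inverse polynomial in $n$.
\end{enumerate}
\end{thm}

Second, the distance is not a function of the spectral measures alone. It remembers the ambient factor, to an extent that we can describe exactly. Recall that $M$ is \emph{McDuff} if $M\cong M\,\overline{\otimes}\,\R$.

\begin{thm}\label{thm2}
Let $M$ and $N$ be $\two$ factors, with $M$ McDuff. Then $W_N\le W_M$ on $\mathcal{M}_f(X)$ if and only if $M$ or $M^{\op}$ embeds into an ultrapower of $N$. In particular, $W_M=W_\R$ on $\mathcal{M}_f(X)$ if and only if $M$ is Connes embeddable. Moreover, there are unital inclusions $M_n\subseteq\R\subseteq M$, with $M$ a $\two$ factor, and diagonal matrices $a,b\in M_n$ such that
\[
d_M(a,b)<d_\R(a,b).
\]
\end{thm}

Among regular nuclear $\cs$-algebras this dependence disappears. The question of when traces exactly determine the distance is raised in the introduction of \cite{JSV}. For convex spectra, the answer is that they always do, once $W_\infty$ is replaced by $W_\R$. Here $\mu_{\tau,x}$ is the spectral measure of $x$ under the trace $\tau$.

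\begin{thm}\label{thm3}
Let $A$ be a simple, separable, unital, nuclear, $\js$-stable $\cs$-algebra with $T(A)\neq\emptyset$. If $x,y\in A$ are normal and have convex spectra, then
\[
d_A(x,y)=\sup_{\tau\in\partial_e(T(A))}W_\R(\mu_{\tau,x},\mu_{\tau,y}).
\]
\end{thm}

The hypotheses on real rank and on $\partial_e(T(A))$ used in \cite{HL,JSV,J1} are not needed. If $A$ also has a unique trace, then every step measure is the spectral measure of a normal element of $A$ with spectrum $X$ \cite[Corollary C]{CGSTW}. By Theorems~\ref{thm1} and~\ref{thm3}, the Weyl problem is thus undecidable in the CAR algebra and in $\js$, even when both spectra are the same square and there is no $K$-theoretic obstruction.

Theorems~\ref{thm1} and~\ref{thm2} come from a single construction, Theorem~\ref{thm:encoding}, which is the main contribution of the article. It encodes any finite system of orthogonality relations between projections of prescribed rational traces into the eigenvalues of two normal matrices. The encoding is valid over all finite factors at once, and its proof is elementary. Undecidability and the existence of a non-embeddable factor then come from the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and Yuen \cite{JNVWY}. The equivalence in Theorem~\ref{thm2} uses the Mackey--Gleason theorem \cite{BW}.

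The closest earlier results have noncommutative input. Goldbring and Hart \cite{GH} showed that the universal theory of $\R$ is uncomputable. Gangbo, Jekel, Nam and Shlyakhtenko \cite{GJNS} showed that an optimal $2$-norm coupling, in the sense of \cite{BV}, of two noncommuting tuples of matrices can require a non-embeddable algebra. Collins and Dykema \cite{CD} showed that Horn's problem with matrix coefficients captures Connes embeddability. The counterparts with purely scalar spectral input have the same answer in every $\two$ factor: see \cite{J2} for the $2$-norm distance between normal elements, and \cite{BCDLT} for Horn's problem. The input of the Weyl problem is only two lists of complex numbers, so all of the noncommutativity has to be forced by one norm inequality.

In \S\ref{section:metrics} we collect the basic properties of the metrics $W_M$. The encoding is carried out in two steps, in \S\ref{section:graphs} and \S\ref{section:normal}. Theorems~\ref{thm1} and~\ref{thm2} are deduced in \S\ref{section:consequences}, and Theorem~\ref{thm3} is proved in \S\ref{section:cstar}.

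\section{Operator Wasserstein metrics}\label{section:metrics}

Recall (see \cite{GS}) that $W_\infty(\mu,\nu)$ is the infimum, over couplings of $\mu$ and $\nu$, of the essential supremum of $|z-z'|$. Equivalently, it is the infimum of those $r>0$ such that $\mu(U)\le\nu(U_r)$ for all Borel sets $U$, where $U_r$ is the open $r$-neighbourhood of $U$.

Two normal elements of a $\two$ factor $M$ with the same spectral measure are approximately unitarily equivalent: match their spectral projections over a fine Borel partition. This gives $d_M(x,y)=W_M(\mu_x,\mu_y)$, and hence the triangle inequality for $W_M$. Every coupling can be realized in a diffuse abelian subalgebra of $M$, so $W_M\le W_\infty$ and
\begin{equation}\label{eqn:lipschitz}
|W_M(\mu,\nu)-W_M(\mu',\nu')|\le W_\infty(\mu,\mu')+W_\infty(\nu,\nu').
\end{equation}
It is clear that $W_{M^{\op}}=W_M$, and that $W_N\le W_M$ whenever $M\subseteq N$. In particular, $W_M\le W_\R$.

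We fix a free ultrafilter $\omega$ on $\nn$ and write $\lambda$ for Lebesgue measure on $X$. Given a probability measure $\mu$ on $X$ and $j\ge2$, partition $X$ into $j^2$ congruent squares. Let $\mu^{(j)}\in\mathcal{M}_f(X)$ be obtained from $(1-\frac1j)\mu+\frac1j\lambda$ by spreading the mass of each square uniformly over it. If $\mu$ is finitely supported with rational weights, then $\mu^{(j)}$ is a step measure.

\begin{proposition}\label{prop:step}
Let $M,N$ be $\two$ factors with $M$ McDuff, and let $\mu,\nu$ be probability measures on $X$. Then
\[
W_M(\mu^{(j)},\nu^{(j)})\le W_M(\mu,\nu)+\tfrac3j,\qquad
W_{N^\omega}(\mu,\nu)\le\limsup_{j\to\infty}W_N(\mu^{(j)},\nu^{(j)}).
\]
\end{proposition}

\begin{proof}
Every nonzero corner of $M$ is isomorphic to $M$. Realize $\mu$ and $\nu$ in a corner of trace $1-\frac1j$, add a common summand with distribution $\lambda$, and apply (\ref{eqn:lipschitz}). This proves the first inequality. The second holds because $\mu^{(j)}\to\mu$ and $\nu^{(j)}\to\nu$ in the $w^*$-topology, so sequences of normal elements with these distributions define normal elements of $N^\omega$ with distributions $\mu$ and $\nu$.
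\end{proof}

For faithful measures, passing to an ultrapower changes nothing. The proof contracts errors of small trace to a point along a quasicentral approximate unit, a device familiar from the quasidiagonality of cones \cite{Voiculescu}.

\begin{proposition}\label{prop:ultra}
If $N^{\mathcal{V}}$ is any ultrapower of a $\two$ factor $N$, then $W_{N^{\mathcal{V}}}=W_N$ on $\mathcal{M}_f(X)$.
\end{proposition}

\begin{proof}
First, $w^*$-convergence of probability measures on $X$ to a faithful $\mu$ implies $W_\infty$-convergence (compare \cite[Proposition 2.2]{J1}). Indeed, let $\eps>0$ and let $c>0$ be a lower bound for the $\mu$-measure of $\eps$-balls. If $U\ne\emptyset$ and $U_{3\eps}\neq X$, then by connectedness $U_{3\eps}\setminus U_\eps$ contains an $\eps$-ball. So if $\mu'$ is within $\min\{c,\eps\}$ of $\mu$ in the L\'evy--Prokhorov metric, then $\mu'(U)\le\mu(U_{3\eps})$ for all $U$.

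Now let $x,y\in N^{\mathcal{V}}$ be normal with distributions $\mu,\nu\in\mathcal{M}_f(X)$. Approximate them to within $\eps$ by normal elements $x_1,y_1$ with finite spectra in $X$. Lift their spectral resolutions to obtain $\tilde x=\sum\alpha_ip_i$ and $\tilde y=\sum\beta_jq_j$ in $\ell^\infty(N)$. Choose $e$ far along a quasicentral approximate unit of the kernel of $\ell^\infty(N)\to N^{\mathcal{V}}$, and set
\[
x'=\Big(1-\sum p_iep_i\Big)\tilde x,\qquad y'=\Big(1-\sum q_jeq_j\Big)\tilde y.
\]
These are normal lifts of $x_1,y_1$. Their spectra lie in $X$, since $X$ is convex and contains $0$, and $\|x'-y'\|\le\|x-y\|+3\eps$. Taking suitable coordinates and letting $\eps\to0$, we obtain measures $\mu_l\to\mu$ and $\nu_l\to\nu$ on $X$ with $\limsup_l W_N(\mu_l,\nu_l)\le\|x-y\|$. The first paragraph and (\ref{eqn:lipschitz}) give $W_N(\mu,\nu)\le\|x-y\|$.
\end{proof}

\section{Orthogonality relations}\label{section:graphs}

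In this section and the next, $Q$ is a finite factor, possibly a matrix algebra. The trace $\Tr$ on $M_n(Q)$ is normalized by $\Tr(1)=n$, and $\|\cdot\|_1$ and $\|\cdot\|_2$ are the associated norms, also on rectangular matrices.

\begin{definition}
A \emph{weighted graph} $\Gamma$ is a finite nonempty simple graph $(V,E)$ together with integers $m$ and $0<m_v<m$ for $v\in V$. Its size is $|\Gamma|=m+|V|$. A \emph{representation of $\Gamma$ over $Q$} is a family of projections $P_v\in M_m(Q)$ with $\Tr P_v=m_v$, such that $P_uP_v=0$ whenever $u\sim v$. The \emph{defect} is
\[
\df_Q(\Gamma)=\inf\Big\{\max_{u\sim v}\|P_uP_v\|_2 \;\Big|\; P_v\in M_m(Q)\text{ projections},\ \Tr P_v=m_v\Big\}.
\]
\end{definition}

Such representations underlie the projective and tracial ranks of graphs \cite{MR,PSSTW}. If $Q$ is a $\two$ factor, projections lift from $Q^\omega$ without change of trace. Hence $\df_{Q^\omega}(\Gamma)=\df_Q(\Gamma)$, and this vanishes exactly when $\Gamma$ has a representation over $Q^\omega$.

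\begin{theorem}\label{thm:encoding}
Given a weighted graph $\Gamma$ and $k\in\nn$, let $n=(|V|+|E|+3)m$. In time polynomial in $|\Gamma|$ and $k$, one can compute diagonal matrices $a,b\in M_n(\qq[i])$ and a rational $\rho>0$, with $1/\rho$ polynomially bounded, such that for every finite factor $Q$:
\begin{enumerate}[(i)]
\item if $\Gamma$ has a representation over $Q$, then $d_{M_n(Q)}(a,b)<1+\rho$;
\item if $d_{M_n(Q)}(a,b)\le1+2\rho$, then $\df_Q(\Gamma)<1/k$.
\end{enumerate}
\end{theorem}

The proof passes through the following intermediate problem.

\begin{definition}
A \emph{datum} $\cD=(s,F,t,G,m,\beta)$ of size $\ell$ consists of diagonal rational $\ell\times\ell$ matrices $s,F,t,G$ of norm at most $1$, an integer $1\le m\le \ell$, and a rational $\beta\in[0,1]$. For a unitary $u\in M_\ell(Q)$, put
\[
Z(u)=uFu^*+G-(usu^*-t)^2.
\]
Let $\val_Q(\cD)$ be the infimum of those $\eta>0$ for which there are a unitary $u$ and a projection $\Pi$ in $M_\ell(Q)$ with
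\begin{equation}\label{eqn:value}
\Tr\Pi=m,\qquad Z(u)+\beta\Pi\ge-\eta.
\end{equation}
\end{definition}

As we will see in (\ref{eqn:expansion}), $Z(u)$ describes to second order the difference of two normal matrices that are close to $1$ and $0$ respectively. The extra term $\beta\Pi$ will be absorbed in \S\ref{section:normal}. Here we use the range of $\Pi$ as the space in which $\Gamma$ is represented. The point is that a small rotation $u$ adjusts an off-diagonal block of $Z(u)$ freely, unless the corresponding eigenvalues satisfy a symmetry condition. We will arrange for this symmetry to occur exactly along the edges of a subdivision of $\Gamma$.

Form a graph $\widehat\Gamma$ as follows. For each $v\in V$, add an isolated vertex $\bar v$ of weight $m-m_v$. Replace each edge $e=\{u,v\}$, arbitrarily oriented, by a path $u\sim e'\sim e''\sim v$, with weights $m_{e'}=m-m_u$ and $m_{e''}=m_u$. Let $I$ be the vertex set of $\widehat\Gamma$. Then
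\[
\ell:=\sum_{i\in I}m_i=\kappa m,\qquad\text{where }\kappa=|V|+|E|.
\]

\begin{lemma}\label{lemma:symmetry}
One can compute in polynomial time rationals $s_i,t_i,F_i,G_i\in[-\frac12,\frac12]$, $i\in I$, with polynomially bounded denominators, such that the numbers
\[
c_{ij}=F_i+G_j-(s_i-t_j)^2
\]
satisfy $c_{ii}=0$ and, for $i\neq j$,
\[
c_{ij}<0,\qquad c_{ij}=c_{ji}\iff i\sim j\text{ in }\widehat\Gamma.
\]
\end{lemma}

\begin{proof}
For points $z=(\sigma,\phi,\psi)$ and $z'=(\sigma',\phi',\psi')$ of $\qq^3$, define the antisymmetric function
\[
\Omega(z,z')=\psi-\psi'+\phi\sigma'-\phi'\sigma.
\]
The set $z^\perp=\{z'\mid\Omega(z,z')=0\}$ is an affine plane parameterized by $(\sigma',\phi')$, and distinct points give distinct planes. If $\sigma\ne\sigma'$, then $z^\perp\cap z'^\perp$ is a line parameterized by its first coordinate. Comparing coefficients shows that this line lies in $z''^\perp$ only if $z''$ is on the line through $z$ and $z'$.

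We choose points $z_i$ one at a time, with distinct integers $\sigma_i$, so that for $i\ne j$ we have $\Omega(z_i,z_j)=0$ if and only if $i\sim j$. Begin with the vertices $v$ and $\bar v$, which are mutually nonadjacent, taking integer points that avoid $z_j^\perp$ and $\{\sigma=\sigma_j\}$ for all earlier $j$. Next, treat each edge $e=\{u,v\}$. Choose an integer point $z_{e'}\in z_u^\perp$ that avoids the other earlier planes $z_j^\perp$, the planes $\{\sigma=\sigma_j\}$, and the lines joining $z_v$ to the other earlier points. The line $z_{e'}^\perp\cap z_v^\perp$ then meets each other earlier plane $z_j^\perp$ at most once, so it contains a suitable $z_{e''}$. At each stage we avoid $O(|I|)$ proper affine subspaces, so the free coordinates can be integers of size $O(|I|)$. The remaining coordinates are determined by at most three levels of this construction, so they have polynomially bounded numerators and denominators.

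For a sufficiently small $\theta>0$, with $1/\theta$ a polynomially bounded integer, put
\[
c_{ij}=-(\sigma_i-\sigma_j)^2+\theta\big(\Omega(z_i,z_j)+(\phi_i-\phi_j)(\sigma_i-\sigma_j)\big).
\]
Then $c_{ii}=0$, $c_{ij}<0$ for $i\ne j$, and $c_{ij}-c_{ji}=2\theta\,\Omega(z_i,z_j)$. The only term of $c_{ij}$ that involves both indices is $2\sigma_i(\sigma_j-\theta\phi_j)$. So $c_{ij}$ has the required form, with $s_i=\sigma_i$ and $t_j=\sigma_j-\theta\phi_j$. Finally, divide the $s_i,t_i$ by a large integer and the $F_i,G_i$ by its square.
\end{proof}

Let $(q_i)_{i\in I}$ be diagonal projections in $M_\ell$ of ranks $m_i$ with sum $1$. For small rational $\eps>0$, let $\cD_\eps$ be the datum given by the integer $m$ of $\Gamma$ and
\[
s=\sum s_iq_i,\quad t=\sum t_iq_i,\quad F=\sum (F_i-\eps)q_i,\quad G=\sum G_iq_i,\quad\beta=\kappa\eps.
\]

\begin{proposition}\label{prop:graph}
There is an integer $K$, given by a fixed polynomial in $|\Gamma|$, such that for $0<\eps\le1/K$ and every finite factor $Q$:
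\begin{enumerate}[(i)]
\item if $\Gamma$ has a representation over $Q$, then $\val_Q(\cD_\eps)\le K\eps^2$;
\item $\df_Q(\Gamma)^2\le K\val_Q(\cD_\eps)/\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof, implied constants are polynomial in $|\Gamma|$. By Lemma~\ref{lemma:symmetry}, the reciprocals of the nonzero numbers among the $c_{ij}$ and $c_{ij}-c_{ji}$ are $O(1)$. Writing $p_l=uq_lu^*$, we have
\begin{equation}\label{eqn:blocks}
q_iZ(u)q_j=-\eps\delta_{ij}q_i+\frac12\sum_{l\in I}(c_{li}+c_{lj})\,q_ip_lq_j.
\end{equation}

(i) Extend the representation to $\widehat\Gamma$ by $P_{\bar v}=1-P_v$, $P_{e'}=1-P_u$ and $P_{e''}=P_u$, so that $\sum_{i\in I}P_i=\kappa1$. Choose isometries $V_i\in M_{m\times m_i}(Q)$ with $V_iV_i^*=P_i$. Then the block matrix $\Pi=\kappa^{-1}(V_i^*V_j)_{i,j}$ is a projection of trace $m$. Define a skew-adjoint block matrix $h$ by
\[
h_{ij}=\frac{2V_i^*V_j}{c_{ij}-c_{ji}}\quad\text{if $i\neq j$ and $i\not\sim j$},
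\]
and $h_{ij}=0$ otherwise. For $u=e^{\eps h}$ we have $p_l=q_l+\eps[h,q_l]+O(\eps^2)$, so by (\ref{eqn:blocks}),
\[
q_iZ(u)q_j=-\eps\delta_{ij}q_i+\tfrac\eps2(c_{ji}-c_{ij})h_{ij}+O(\eps^2)=-\eps V_i^*V_j+O(\eps^2).
\]
The last equality holds for $i\sim j$ because then $V_i^*V_j=0$. Thus $Z(u)+\beta\Pi=O(\eps^2)$.

(ii) Suppose that (\ref{eqn:value}) holds, so that $B=Z(u)+\kappa\eps\Pi+\eta\ge0$. As $\kappa m=\ell$,
\[
0\le\Tr B=\eta \ell-\sum_{l\neq i}|c_{li}|\,\|p_lq_i\|_2^2.
\]
Hence $\|B\|_1=O(\eta)$, and $\|p_lq_i\|_2^2=O(\eta)$ for $l\ne i$. Let $i=j$ or $i\sim j$. Since $c_{ij}\sum_lq_ip_lq_j=0$, we may replace the coefficient $c_{li}+c_{lj}$ in (\ref{eqn:blocks}) by $c_{li}+c_{lj}-c_{ij}$. This vanishes for $l\in\{i,j\}$, because $c_{ij}=c_{ji}$. For every other $l$, the Cauchy--Schwarz inequality gives $\|q_ip_lq_j\|_1=O(\eta)$. Therefore,
\begin{equation}\label{eqn:gram}
\|\kappa q_i\Pi q_j-\delta_{ij}q_i\|_1=O(\eta/\eps)\qquad\text{if $i=j$ or $i\sim j$}.
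\end{equation}

Write $\kappa\Pi=(Y_i^*Y_j)_{i,j}$, with $Y_i\in M_{m\times m_i}(Q)$ of norm at most $\sqrt\kappa$. Since $Q$ is a finite factor, $Y_i=V_i|Y_i|$ for some isometry $V_i$. We have
\[
\|Y_i-V_i\|_2^2\le\|Y_i^*Y_i-1\|_1,\qquad \|Y_i^*Y_j\|_2^2\le\kappa\|Y_i^*Y_j\|_1.
\]
By (\ref{eqn:gram}), the projections $P_i=V_iV_i^*$ satisfy $\|P_iP_j\|_2^2=O(\eta/\eps)$ whenever $i\sim j$. If $P,P'\in M_m(Q)$ are projections with $\Tr P+\Tr P'=m$, then $\|P+P'-1\|_2^2=2\|PP'\|_2^2$. Applying this twice along the path $u\sim e'\sim e''\sim v$ gives $\|P_u-P_{e''}\|_2^2=O(\eta/\eps)$, and so $\|P_uP_v\|_2^2=O(\eta/\eps)$.
\end{proof}

\section{Normal matrices}\label{section:normal}

We now show that the term $\beta\Pi$ can be simulated by adding three eigenvalues, each of multiplicity $m$, to each of two normal matrices. In this section all implied constants are universal, and $O(\cdot)$ refers to the norm of an operator or vector.

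Fix a datum $\cD=(s,F,t,G,m,\beta)$ of size $\ell$ and a small rational $\delta>0$. Let $n=\ell+3m$, and let $q_0,q,q_1$ be the projections onto the summands of $\cc^n=\cc^{2m}\oplus\cc^\ell\oplus\cc^m$. We regard $s,F,t,G$ as supported on $q$. Put $\gamma=\frac32$ and $L=\delta^{-7}$, and define matrices supported on $q_0$ by
\[
S=\begin{pmatrix}0&1_m\\1_m&0\end{pmatrix},\qquad T=\begin{pmatrix}0&1_m\\1_m&\gamma1_m\end{pmatrix}.
\]
Their eigenvalues on $q_0$ are $\pm1$ and $2,-\frac12$ respectively, and $S^2=q_0$, $T^2=\gamma T+q_0$. Set
\begin{align*}
\tilde s&=S+\delta s,&\tilde F&=\delta^2F-q+Lq_1,\\
\tilde t&=T+\delta t,&\tilde G&=\delta^2G+q+\gamma^2\beta\delta^2q_0+Lq_1,
\end{align*}
and
\begin{equation}\label{eqn:ab}
a=1+i\delta^{10}\tilde s-\tfrac12\delta^{20}\tilde F,\qquad b=i\delta^{10}\tilde t+\tfrac12\delta^{20}\tilde G.
\end{equation}
Since $[\tilde s,\tilde F]=[\tilde t,\tilde G]=0$, these are normal matrices, with explicit eigenvalues in $\qq[i]$.

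\begin{proposition}\label{prop:normal}
There is a universal integer $C$ with the following property. Let $\delta\le1/C$, let $Q$ be a finite factor, and put $\Delta=\delta^{-22}\big(d_{M_n(Q)}(a,b)^2-1\big)$. Then:
\begin{enumerate}[(i)]
\item $\Delta\le\val_Q(\cD)+C\delta$;
\item if $0<\eta\le\frac12$ and $\Delta<\eta$, then $\val_Q(\cD)\le2\eta+C\delta$.
\end{enumerate}
\end{proposition}

For a unitary $u\in M_n(Q)$, put $D(u)=u\tilde su^*-\tilde t$ and $\tilde Z(u)=u\tilde Fu^*+\tilde G-D(u)^2$. Expanding (\ref{eqn:ab}), with an error of $O(\delta^{30}L+\delta^{40}L^2)$, gives
\begin{equation}\label{eqn:expansion}
|uau^*-b|^2=1-\delta^{20}\tilde Z(u)+O(\delta^{23}).
\end{equation}
So, up to $O(\delta)$, $\Delta$ is the infimum of the real $\eta$ such that $\tilde Z(u)\ge-\eta\delta^2$ for some $u$. We separate off the large terms by writing $\tilde Z(u)=Z_0(u)+L(uq_1u^*+q_1)$, where
\begin{equation}\label{eqn:Z0}
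Z_0(u)=q-uqu^*+\delta^2(uFu^*+G+\gamma^2\beta q_0)-D(u)^2.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:normal}(i)]
Let $\eta>\val_Q(\cD)$. After conjugating $s$ and $F$ in the corner $q$, we have $Z+\beta\Pi\ge-\eta q$, where $Z=F+G-(s-t)^2$ and $\Pi\le q$ has trace $m$. Let $w,w'$ be the two diagonal blocks of $q_0$, and let $J$ be the matrix unit with $J^*J=w$ and $JJ^*=w'$. Thus $S=J+J^*$ and $T=S+\gamma w'$. Choose $V\in qM_n(Q)w$ with $V^*V=\gamma^2\beta w$ and $VV^*=\gamma^2\beta\Pi$, and put
\[
Y=(s-t)V,\qquad H=\delta VJ^*+\delta^2Y,\qquad u=\exp(H-H^*).
\]
As $H=qHq_0$, we have
\[
q-uqu^*=uq_0u^*-q_0=H+H^*+\delta^2(VV^*-\gamma^2\beta w')+O(\delta^3).
\]
Also $D(u)=-\gamma w'+\delta D_1+O(\delta^2)$, where $D_1=V+V^*+s-t$ satisfies
\[
w'D_1=0,\qquad D_1^2=\gamma^2\beta w+VV^*+(s-t)^2+Y+Y^*.
\]
On substituting into (\ref{eqn:Z0}), the terms $Y+Y^*$, $VV^*$ and $\gamma^2\beta q_0$ cancel, leaving
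\[
Z_0(u)=-\gamma^2w'+\delta(VJ^*+JV^*)+\delta^2Z+w'R+R^*w'+O(\delta^3)
\]
for some $R=O(\delta^2)$. Let $c=J-\delta\gamma^{-2}V$. The first two terms equal $-\gamma^2cc^*+\delta^2\beta\Pi$. Since $w'=cJ^*+O(\delta)$, we have $w'R+R^*w'\ge-cc^*-O(\delta^3)$. Moreover, $c^*c=(1+\delta^2\beta\gamma^{-2})w$, so the range projection $e$ of $c$ has trace $m$, and $(\gamma^2+1)cc^*\le4e$. Hence
\[
Z_0(u)\ge-4e-\eta\delta^2-O(\delta^3).
\]

The projections $e$ and $q_1$ are orthogonal and equivalent, and $u$ commutes with $q_1$. Let $v$ be the unitary that rotates $q_1$ towards $e$ through the angle $\delta^3$. Then $Z_0(vu)=Z_0(u)+O(\delta^3)$, while for small $\delta$,
\[
L(vq_1v^*+q_1)\ge\delta^{-7}(1-\cos\delta^3)(e+q_1)\ge4e.
\]
So $\tilde Z(vu)\ge-(\eta+O(\delta))\delta^2$, as required.
\end{proof}

For the converse we use a standard fact about projections $e,f$ in a finite factor:
\begin{equation}\label{eqn:projections}
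\Tr e\ge\Tr f\ \text{ and }\ \|(1-f)e\|<1\quad\Longrightarrow\quad\|e-f\|=\|(1-f)e\|.
\end{equation}
Indeed, $fe$ is bounded below on the range of $e$, so by comparison of traces it maps onto the range of $f$, and its adjoint has the same lower bound.

\begin{proof}[Proof of Proposition~\ref{prop:normal}(ii)]
By (\ref{eqn:expansion}), it suffices to assume that $\tilde Z(u)\ge-\eta\delta^2$ with $0<\eta\le1$, and to prove that $\val_Q(\cD)\le2\eta+O(\delta)$. Nothing is assumed about $u$, so we must first recover its approximate block structure.

Put $p_0=uq_0u^*$ and $p=uqu^*$, and from now on write $S,s,F$ for $uSu^*,usu^*,uFu^*$. Thus $S^2=p_0$, the elements $s,F$ are supported on $p$, and
\[
D=S-T+\delta(s-t),\qquad Z_0=q-p+\delta^2(F+G+\gamma^2\beta q_0)-D^2.
\]
The projection $e=(p_0+p)\wedge(q_0+q)$ has trace at least $n-2m=\ell+m$. It annihilates the terms involving $L$, so
\begin{equation}\label{eqn:positive}
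e(Z_0+\eta\delta^2)e\ge0.
\end{equation}

\underline{Step 1}: the corner $q_0$. Both $e$ and $q_0$ lie under $q_0+q$, so $\Tr(e\wedge q_0)\ge m$. Choose $w\le e\wedge q_0$ of trace $m$, and put $w'=q_0-w$. Compressing (\ref{eqn:positive}) by $w$ and using $F\le p$ gives
\begin{equation}\label{eqn:budget}
(1-\delta^2)wpw+wD^2w\le(\gamma^2\beta+\eta)\delta^2w.
\end{equation}
So $(1-p_0)w=pw=O(\delta)$ and $Dw=O(\delta)$, whence $Sw=Tw+O(\delta)$. It follows that
\[
w+\gamma wTw=wT^2w=wS^2w+O(\delta)=w+O(\delta).
\]
Thus $wTw=O(\delta)$ and $|w'Tw|^2=w+O(\delta)$. The polar part $J$ of $w'Tw$ therefore has $J^*J=w$ and, by comparison of traces, $JJ^*=w'$. Using the quadratic equations for $S$ and $T$, we obtain
\begin{equation}\label{eqn:relations}
\begin{aligned}
Sw&=J+O(\delta),&\qquad SJ&=w+O(\delta),\\
Tw&=J+O(\delta),& TJ&=w+\gamma J+O(\delta).
\end{aligned}
\end{equation}
In particular $(1-p_0)J=O(\delta)$, so $(1-p_0)q_0=O(\delta)$. By (\ref{eqn:projections}), $p_0=q_0+O(\delta)$.

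\underline{Step 2}: the corner $q$. Let $e'=e-w$, so that $\Tr e'\ge\ell$. For a unit vector $\xi$ in the range of $e'$, put
\[
\alpha=q_0\xi=w'\xi,\qquad\alpha'=p_0\xi=\alpha+O(\delta).
\]
Then $(q-p)\xi=\alpha'-\alpha$. By (\ref{eqn:relations}), $D\xi=(S-T)\alpha+O(\delta)=-\gamma\alpha+O(\delta)$. Hence
\[
-\delta^2\le\langle Z_0\xi,\xi\rangle=\|\alpha'\|^2-\|\alpha\|^2-\|D\xi\|^2+O(\delta^2)=-\gamma^2\|\alpha\|^2+O(\delta\|\alpha\|+\delta^2).
\]
So $\alpha$, $\alpha'$ and $D\xi$ are $O(\delta)$, and $\langle Z_0\xi,\xi\rangle=O(\delta^2)$. Since $(1-q)\xi=\alpha$ and $(1-p)\xi=\alpha'$, (\ref{eqn:projections}) gives
\begin{equation}\label{eqn:close}
e'=q+O(\delta)=p+O(\delta).
\end{equation}

\underline{Step 3}: second-order terms. Let $\chi$ be a unit vector in the range of $w$. By Step~1, $\langle Z_0\chi,\chi\rangle=O(\delta^2)$, so the Cauchy--Schwarz inequality for (\ref{eqn:positive}) gives $\langle Z_0\xi,\chi\rangle=O(\delta^2)$. On the other hand, $\langle Z_0\xi,\chi\rangle=\langle\alpha',\chi\rangle+O(\delta^2)$. Thus $w\alpha'=O(\delta^2)$. Also $(1-q_0)\alpha'=(1-q_0)p_0\alpha'=O(\delta^2)$. So with $\zeta=w'(\alpha'-\alpha)=O(\delta)$, we have
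\[
\alpha'=\alpha+\zeta+O(\delta^2).
\]
Now $D\xi=S\alpha'-T\alpha+\delta(s-t)\xi$. The adjoints of (\ref{eqn:relations}), together with $q_0s=O(\delta)$ and $(1-q_0)S=O(\delta)$, give its three components:
\begin{align*}
wD\xi&=J^*\zeta+O(\delta^2),\\
w'D\xi&=-\gamma\alpha+O(\delta^2),\\
(1-q_0)D\xi&=\delta(s-t)\xi+O(\delta^2).
\end{align*}
Writing $Z=F+G-(s-t)^2$, we conclude that
\begin{align*}
\langle Z_0\xi,\xi\rangle&=\|\alpha+\zeta\|^2-\|\alpha\|^2-\|\zeta\|^2-\gamma^2\|\alpha\|^2+\delta^2\langle Z\xi,\xi\rangle+O(\delta^3)\\
&\le\gamma^{-2}\|\zeta\|^2+\delta^2\langle Z\xi,\xi\rangle+O(\delta^3)\\
&=\gamma^{-2}\|wD\xi\|^2+\delta^2\langle Z\xi,\xi\rangle+O(\delta^3).
\end{align*}

Let $B=(\gamma\delta)^{-2}DwD\ge0$. We have shown that $e'(Z+B)e'\ge-\eta-O(\delta)$. The support of $B$ has trace at most $m$, and $\|B\|\le\beta+\eta$ by (\ref{eqn:budget}). So $qBq\le(\beta+\eta)\Pi$ for some projection $\Pi\le q$ of trace $m$. By (\ref{eqn:close}), there is a unitary $v=1+O(\delta)$ with $vpv^*=q$, and
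\[
vFv^*+G-(vsv^*-t)^2+\beta\Pi\ge-(2\eta+O(\delta))q.
\]
Since $vu$ commutes with $q$, this is (\ref{eqn:value}) for the unitary $vuq\in M_\ell(Q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:encoding}]
With $K$ and $C$ as in Propositions~\ref{prop:graph} and~\ref{prop:normal}, set
\[
\eps=\frac{1}{8K(K+C+1)k^2},\quad\delta=\eps^2,\quad\eta=(K+C+1)\eps^2,\quad\rho=\tfrac12\eta\delta^{22}.
\]
Let $a,b$ be diagonalizations of the matrices (\ref{eqn:ab}) for the datum $\cD_\eps$, and write $d=d_{M_n(Q)}(a,b)$. If $\Gamma$ has a representation over $Q$, then $\Delta\le(K+C)\eps^2<\eta$, so $d^2<1+2\rho$ and $d<1+\rho$. If $d\le1+2\rho$, then $d^2<1+6\rho$, so $\Delta<3\eta\le\frac12$. Hence $\val_Q(\cD_\eps)\le7\eta$ and $\df_Q(\Gamma)^2\le7K\eta/\eps<k^{-2}$.
\end{proof}

\section{Computability and embeddability}\label{section:consequences}

A common rational dilation and translation moves the spectra of the matrices $a,b$ of Theorem~\ref{thm:encoding} into $X$, and multiplies all distances by a known rational factor. We make this change whenever we apply Proposition~\ref{prop:step}.

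\subsection{Undecidability}

By a \emph{game} we mean a finite set $\Sigma$ of questions, an integer $l\ge2$, and a set $\Lambda\subseteq(\Sigma\times\zz/l)^2$ of forbidden pairs. A \emph{perfect strategy} in $Q$ consists of projections $P_{x,i}\in Q$ with $\sum_{i\in\zz/l}P_{x,i}=1$ for each $x\in\Sigma$, such that $P_{x,i}P_{y,j}=0$ for every pair in $\Lambda$. We use $\mathrm{MIP}^*=\mathrm{RE}$ in the following form.

\begin{theorem}[\cite{JNVWY}]\label{thm:mip}
There is a computable map from Turing machines to games such that, if the machine halts, the game has a perfect strategy in a matrix algebra, and otherwise it has no perfect strategy in $\R^\omega$.
\end{theorem}

See also \cite[Theorem 1.1]{BCV} for the synchronous formulation. In the nonhalting case, these sources bound the winning probability of every matrix strategy by $\frac12$. This excludes a perfect strategy in $\R^\omega$, whose correlations would be limits of matrix correlations.

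\begin{lemma}\label{lemma:game}
From a game one can compute a weighted graph that has a representation over a finite factor $Q$ if and only if the game has a perfect strategy in $Q$.
\end{lemma}

\begin{proof}
Give each question $x$ a twin $x'$. Replace each forbidden pair $((x,i),(y,j))$ by $((x,i),(y',j))$, and forbid $((x,i),(x',j))$ whenever $i\neq j$. This does not affect the existence of a perfect strategy, and now every forbidden pair involves distinct questions. We keep the notation $\Sigma,\Lambda$ for the new game.

Let $m=1+|\Sigma|(l-1)$. Take a vertex $o$ of weight $1$, vertices $x\in\Sigma$ of weight $l-1$, and vertices $(x,i)$ of weight $1$. Make $\{o\}\cup\Sigma$ a clique. Join $(x,i)$ to every $y\in\Sigma\setminus\{x\}$ and to every $(x,j)$ with $j\ne i$, and join all pairs in $\Lambda$.

Let $(R_v)$ be a representation. Comparing traces gives $R_o+\sum_xR_x=1$ and $\sum_iR_{x,i}=R_o+R_x$. So $R_{x,i}R_{y,j}=R_{x,i}R_oR_{y,j}$ for $x\neq y$. The positive elements $P_{x,i}=R_oR_{x,i}R_o$ of $R_oM_m(Q)R_o\cong Q$ therefore sum over $i$ to the unit, and are orthogonal along $\Lambda$. The relations between twins give $P_{x,i}=P_{x,i}P_{x',i}=P_{x',i}$, so these elements are projections.

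Conversely, given a perfect strategy, let $R_o$ and the $R_x$ be diagonal scalar projections of the required ranks with sum $1$. Define $R_{x,i}=\diag(P_{x,i},P_{x,i+1},\dots,P_{x,i+l-1})$ on $R_o+R_x$, with the first entry on $R_o$. This is a representation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
(i) Given a Turing machine, compute a graph $\Gamma$ by Theorem~\ref{thm:mip} and Lemma~\ref{lemma:game}, and then $a_k,b_k,\rho_k$ for $k\in\nn$ by Theorem~\ref{thm:encoding}. Note that
\[
d_{M_n(\R)}(a_k,b_k)\le\inf_ld_{M_{nl}}(a_k\otimes1_l,b_k\otimes1_l).
\]
If the machine halts, both quantities are less than $1+\rho_k$ for every $k$. Otherwise $\df_\R(\Gamma)>0$, and both exceed $1+2\rho_k$ for some $k$. An algorithm that approximates either quantity would let us search for such a $k$, and so enumerate the nonhalting machines. This is impossible.

(ii) Let $\mu_k,\nu_k$ be the spectral measures of $a_k,b_k$, moved into $X$, and let $r_k$ be the rescaled value of $1+\rho_k$. If the machine halts, Proposition~\ref{prop:step} gives
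\[
W_\R(\mu_k^{(j)},\nu_k^{(j)})\le r_k+\tfrac3j\qquad\text{for all $j$ and $k$}.
\]
Conversely, these inequalities imply that $W_{\R^\omega}(\mu_k,\nu_k)\le r_k$ for all $k$. Then $\df_{\R^\omega}(\Gamma)=0$ and the machine halts. An approximation algorithm would eventually detect any failure of the inequalities, and would again enumerate the nonhalting machines.

(iii) We reduce from $3$-colourability, using a gadget of Peeters \cite{Peeters}. Take $m=3$ and all weights $1$. A \emph{prism} consists of triangles $x_1x_2x_3$ and $y_1y_2y_3$ and the edges $x_j\sim y_j$. A representation of it over $\cc$ gives two orthonormal bases of $\cc^3$ whose transition matrix has zero diagonal. Orthogonality of the rows forces each column to have only one nonzero entry, so $\Tr(P_{x_1}P_{y_2})\in\{0,1\}$. Any assignment of colours to $x_1$ and $y_2$ extends to a $3$-colouring of the prism.

Given a graph $\Gamma_0$, form $\Gamma$ by adding a triangle $o_1o_2o_3$ and, for each vertex $v$ of $\Gamma_0$ and each $i$, a prism with $x_1=v$, $y_2=o_i$ and four new vertices. A $3$-colouring of $\Gamma_0$ extends to $\Gamma$, and gives a representation by coordinate projections. Conversely, by compactness there is a universal $k\ge10$ such that, if all edge errors are less than $1/k$, then each $\Tr(P_vP_{o_i})$ is within $0.01$ of $\{0,1\}$ and $\|\sum_iP_{o_i}-1\|<0.01$. Each $v$ then has an $i$ with $\Tr(P_vP_{o_i})\ge0.99$, and adjacent vertices cannot share this $i$. So $\Gamma_0$ is $3$-colourable. For this $k$, Theorem~\ref{thm:encoding} gives $d_{M_n}(a,b)<1+\rho$ if $\Gamma_0$ is $3$-colourable, and $d_{M_n}(a,b)>1+2\rho$ otherwise.
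\end{proof}

\begin{remark}
For each fixed $l$, one can approximate $d_{M_{nl}}(a\otimes1_l,b\otimes1_l)$ by searching a net in the unitary group. So Theorem~\ref{thm1}(i) shows that amplification can strictly decrease the distance between unitary orbits of normal matrices, and that there is no computable bound on the amplification needed to approach the infimum. See \cite{MSZ} for other results on orbit distances under amplification.
\end{remark}

\subsection{Dependence on the factor}

\begin{lemma}\label{lemma:gleason}
Let $M,N$ be $\two$ factors with $M$ McDuff. Suppose that, for every weighted graph with a representation over $M$ and every $\eps>0$, there are projections $P_v\in N$ with $\tau(P_v)=m_v/m$ and $\tau(P_uP_v)<\eps$ for $u\sim v$. Then $M$ or $M^{\op}$ embeds into an ultrapower of $N$.
\end{lemma}

\begin{proof}
Let $\mathcal{F}$ be a finite set of nontrivial projections in $M$, and let $\eps>0$. Under each $p\in\mathcal{F}$, choose a nonzero projection whose trace is rational and within $\eps$ of $\tau(p)$. Let $m$ be a common denominator. As $M\cong M_m(M)$, these subprojections represent over $M$ a weighted graph on $\mathcal{F}$ in which $p\sim p'$ when $pp'=0$. Apply the hypothesis, and pass to a cofinal ultrafilter $\mathcal{V}$ on the pairs $(\mathcal{F},\eps)$. This gives a map $\theta$ from the projections of $M$ to those of $N^{\mathcal{V}}$ that preserves traces and orthogonality, where we set $\theta(0)=0$ and $\theta(1)=1$.

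If $pp'=0$, then both $\theta(p)+\theta(p')$ and $\theta(p+p')$ are orthogonal to $\theta(1-p-p')$ and have the complementary trace. They are therefore equal. By the Mackey--Gleason theorem \cite{BW}, a bounded, finitely additive, Banach-space-valued map on the projections of a von Neumann algebra with no type $\mathrm{I}_2$ summand extends to a bounded linear map. The extension of $\theta$ preserves squares of self-adjoint elements of finite spectrum, so is a Jordan $^*$-homomorphism. By \cite[Theorem 3.3]{Stormer}, it is the sum of a $^*$-homomorphism and a $^*$-antihomomorphism into the von Neumann algebra generated by its image.

So there is a nonzero $^*$-homomorphism $\pi\colon M_0\to N^{\mathcal{V}}$, where $M_0$ is $M$ or $M^{\op}$. By uniqueness of the trace, $\pi$ scales it by a constant. Choose a projection $p\in M_0$ with $\tau(\pi(p))=1/l$ for some integer $l$. Then $M_0\cong pM_0p$ embeds unitally into $\pi(p)N^{\mathcal{V}}\pi(p)$, and hence diagonally into $M_l(\pi(p)N^{\mathcal{V}}\pi(p))\cong N^{\mathcal{V}}$.
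\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
If $M$ or $M^{\op}$ embeds into $N^{\mathcal{V}}$, then $W_N=W_{N^{\mathcal{V}}}\le W_M$ on $\mathcal{M}_f(X)$ by Proposition~\ref{prop:ultra}.

Conversely, suppose that $W_N\le W_M$ on $\mathcal{M}_f(X)$. By Proposition~\ref{prop:step} and rescaling, $W_{N^\omega}\le W_M$ on all compactly supported measures. Let $\Gamma$ have a representation over $M$, let $n$ be as in Theorem~\ref{thm:encoding}, and write $N=M_n(Q)$. Since $M_n(M)\cong M$, for every $k$ we have
\[
d_{M_n(Q^\omega)}(a,b)\le d_{M_n(M)}(a,b)<1+\rho.
\]
Hence $\df_Q(\Gamma)=\df_{Q^\omega}(\Gamma)=0$. As $m$ divides $n$, $M_m(Q)$ embeds unitally into $N$, so Lemma~\ref{lemma:gleason} applies. The statement about Connes embeddability follows from $W_M\le W_\R$ and $\R\cong\R^{\op}$.

Finally, by \cite{JNVWY} there is a $\two$ factor that embeds into no ultrapower of $\R$. Let $M$ be its tensor product with $\R$. By Lemma~\ref{lemma:gleason}, some $\Gamma$ has a representation over $M$ and has $\df_\R(\Gamma)>0$. For large $k$, Theorem~\ref{thm:encoding} gives $d_{M_n(M)}(a,b)<1+\rho<d_{M_n(\R)}(a,b)$, and $M_n(\R)\cong\R$.
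\end{proof}

\section{Optimal unitary conjugation in $\js$-stable algebras}\label{section:cstar}

Let $A$ be as in Theorem~\ref{thm3}. Put $A_\infty=\ell^\infty(A)/c_0(A)$, and let $\mathcal{J}\subseteq A_\infty$ be the ideal of sequences $(a_n)$ with $\sup_{\tau\in T(A)}\tau(a_n^*a_n)\to0$. We use two results from classification theory.
\begin{enumerate}[(a)]
\item $A$ has complemented partitions of unity \cite[Definition 3.1 and Theorem I]{CETWW}. In particular, suppose that $g_1,\dots,g_l\in A_+$ satisfy $\sup_{\tau\in T(A)}\min_i\tau(g_i)<\eps$. Then the uniform tracial ultrapower of $A$ contains projections $p_1,\dots,p_l$ that commute with $A$, sum to $1$, and satisfy $\tau(p_ig_i)\le\eps\tau(p_i)$ for all limit traces $\tau$.
\item Let $Y\subseteq\cc$ be compact and convex, let $\varphi\colon C(Y)\to A$ be a unital embedding, and let $\psi\colon C(Y)\to A_\infty$ be a unital $^*$-homomorphism with $\tau\circ\psi=\tau\circ\varphi$ for every limit trace $\tau$. Then $\varphi$ and $\psi$ are unitarily equivalent in $A_\infty$.
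\end{enumerate}
Statement (b) is a case of \cite[Theorem 1.1]{CGSTW}. Indeed, limit traces have dense convex hull in $T(A_\infty)$, and both maps are full \cite[Lemma 4.10, Propositions 4.16 and 4.17]{CGSTW}. Since $Y$ is contractible, the total invariant of a unital map from $C(Y)$ reduces to its tracial part. The same reduction is used in \cite{J2}.

\begin{proof}[Proof of Theorem~\ref{thm3}]
For extremal $\tau$ we have $\pi_\tau(A)''\cong\R$ by Connes' theorem \cite{Connes}. So $d_A(x,y)$ is at least the stated supremum. Let $r$ be larger than this supremum. We show that $d_A(x,y)\le r$.

\underline{Step 1}: conjugation in trace. Call $(h,z)$ \emph{admissible} if $h=h^*$, $\|h\|\le\pi$ and $\|z\|\le r$, and write
\[
g(h,z)=|e^{ih}xe^{-ih}-y-z|^2.
\]
Fix $\eps>0$. For extremal $\tau$, there is an admissible pair in $\pi_\tau(A)''$ with $g(h,z)=0$. By Kaplansky's density theorem, there is one in $A$ with $\tau(g(h,z))<\eps$, and it can be taken from a fixed countable dense set of admissible pairs. For arbitrary $\tau$, the central decomposition expresses $\pi_\tau(A)''$ as a direct integral over extremal traces. Partition these into countably many Borel sets, on each of which a single pair works. Combining the pairs along the corresponding central projections, and using Kaplansky's theorem again, gives an admissible pair in $A$ with $\tau(g(h,z))<\eps$.

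By compactness of $T(A)$, finitely many admissible pairs $(h_i,z_i)$ give elements $g_i=g(h_i,z_i)$ as in (a). The pair $(\sum p_ih_i,\sum p_iz_i)$ is admissible, and its error $\sum p_ig_i$ is at most $\eps$ on every limit trace. A suitable term of an admissible lift is a pair in $A$ with $\sup_{\tau\in T(A)}\tau(g(h,z))<2\eps$. Letting $\eps\to0$, we obtain a unitary $u\in A_\infty$ and $z\in A_\infty$ with
\[
\|z\|\le r,\qquad c:=uxu^*-y-z\in\mathcal{J}.
\]

\underline{Step 2}: conjugation in norm. A quasicentral approximate unit and a diagonal argument, as in \cite[\S4]{KR}, provide a positive contraction $e\in\mathcal{J}$ that commutes with $uxu^*$ and $y$ and satisfies $ec=c$. Fix an extremal trace $\tau_0$, and let $x_0=\tau_0(x)$ and $y_0=\tau_0(y)$. By convexity, $x_0\in\sigma(x)$ and $y_0\in\sigma(y)$. Also $|x_0-y_0|\le r$, by (\ref{eqn:WM}). The elements
\[
x'=(1-e)uxu^*+x_0e,\qquad y'=(1-e)y+y_0e
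\]
are normal, with spectra contained in $\sigma(x)$ and $\sigma(y)$ respectively. Their difference
\[
x'-y'=(1-e)^{1/2}z(1-e)^{1/2}+e^{1/2}(x_0-y_0)e^{1/2}
\]
has norm at most $r$. Modulo $\mathcal{J}$, they agree with $uxu^*$ and $y$. By (b), $x'$ is unitarily equivalent to $x$, and $y'$ to $y$, in $A_\infty$. Unitaries in $A_\infty$ lift to sequences of unitaries in $A$, so $d_A(x,y)\le r$.
\end{proof}

\begin{remark}
Nuclearity cannot be omitted from Theorem~\ref{thm3}. By Theorem~\ref{thm2}, some $\two$ factor contains normal elements $x,y$ with spectrum $X$ and $\|x-y\|<W_\R(\mu_x,\mu_y)$. Repeatedly adjoining unitaries that implement Dixmier averaging gives a simple, separable, unital, monotracial $\cs$-subalgebra that contains $x$ and $y$. The formula fails in its tensor product with $\js$.
\end{remark}

\end{document}
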